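\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lt}{\mathrm{l}}
\newcommand{\rt}{\mathrm{r}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The universal density jump in a chain of atoms]{Condensation and the universal density jump in a chain of atoms with inverse-square attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study identical atoms on the line whose pair potential has a hard core and an attractive tail $-c/r^2$. We prove that every such chain condenses at low temperature and that every jump of the density satisfies $\beta c(\rho_+-\rho_-)^2\ge2$, so that coexistence cannot end in an ordinary critical point. Our main result is that coexistence is stable under changes of temperature whenever $2<\beta c(\rho_+-\rho_-)^2<4$. For hard rods with a van der Waals attraction of large finite range and an inverse-square tail, this yields the universal jump predicted by Anderson and Yuval: at the highest temperature at which two phases coexist, $\beta c(\rho_+-\rho_-)^2$ equals $2$ exactly.

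The proofs need no correlation inequalities and no symmetry between the phases. The key step is a deterministic estimate that lets us exchange segments of two configurations at a cost independent of their length.

\smallskip\noindent\emph{Keywords}: Equilibrium statistical mechanics; chains of atoms; first-order phase transition; Thouless effect.

\smallskip\noindent\emph{Mathematics Subject Classification (2020)}: 82B21, 82B26, 60K35.
\end{abstract}

\maketitle

\section{Introduction}

Whether matter stays in one piece in thermal equilibrium is decided by a competition between the energy of a free surface and the entropy of its position. In one dimension the entropy usually wins. For a Lennard-Jones chain with first and second neighbor interactions, Jansen, K\"onig, Schmidt and Theil \cite{JKST} showed that a stretched chain of $N$ atoms at low temperature has a number of cracks proportional to $N$. More generally, there is no phase transition if the potential decays like $r^{-s}$ with $s>2$ \cite{GM70}. The balance shifts at $s=2$, where the surface energy grows logarithmically and is thus comparable to the entropy. This article asks when and how such a chain condenses.

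For the Ising chain with inverse-square couplings, Thouless \cite{Tho69} argued that the magnetization cannot vanish continuously, and the renormalization analysis of Anderson and Yuval \cite{AY71} predicts the size of its jump. Fr\"ohlich and Spencer \cite{FS82} proved that there is a phase transition. Simon and Sokal \cite{SS81} made Thouless's argument rigorous under a hypothesis on the decay of correlations. The predicted \emph{inequality} was then proved for percolation, Ising and Potts models by random-cluster methods \cite{AN86,ACCN88}; see also \cite{DGT24}. The predicted \emph{equality} is known in the limit of infinitely strong nearest neighbor coupling \cite{IN88}. To our knowledge it has not been established at finite couplings in any of these models.

Much less is known for atoms in the continuum, which have no random-cluster representation and no symmetry between vapor and condensate. Johansson \cite{Joh91,Joh95} proved separation of phases at low temperature for gases with power-law repulsion and slowly decaying attraction, including the inverse square. Hard rods with exponential attraction condense only in the limit of infinite range \cite{KUH63,LP66}. For continuum transitions in higher dimensions, obtained with many-body or specially constructed interactions, see \cite{LMP99,HJLP25,DR26,OAI26}.

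Our results concern the number $\theta=\beta c(\rho_+-\rho_-)^2$ attached to a jump of the density from $\rho_-$ to $\rho_+$. For all potentials with a hard core and a tail $-c/r^2$ we show: (i) every jump has $\theta\ge2$; (ii) jumps occur at low temperature; (iii) a jump with $2<\theta<4$ survives small changes of temperature. Consequently there is a highest temperature of coexistence, and at that temperature $\theta=2$ or $\theta\geq4$. We do not exclude the second alternative for general potentials. We do exclude it for the van der Waals chain with an inverse-square tail, and so obtain the exact universal jump for a continuum fluid (Theorem~\ref{thm:vdw}). Statement (ii) extends Johansson's low-temperature transition to general short-range parts.

The hardest statement is (iii), because nothing is assumed about the two phases. Cutting a configuration and gluing it to another one at length scale $L$ naturally produces errors $L^{o(1)}$. These are harmless once interfaces are known to be sharp, but too large to prove that they are. We remove them by averaging over the position of the cut (Lemma~\ref{lem:corner}). Several other ingredients are borrowed. The reflection of blocks comes from reflection positivity \cite{FILS78}, the induction over scales follows the pattern of \cite{NS86,DGT24}, and the exchange of segments between two replicas is a relative of cluster swapping \cite{She05}. Flatness is measured with Jones's square function \cite{Jon90}.

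Section~\ref{sec:model} states the results, and Section~\ref{sec:ingr} collects standard facts and heuristics. Section~\ref{sec:weights} introduces the basic weights and proves (i). Section~\ref{sec:crit} gives a finite-size criterion for coexistence. We verify it in Section~\ref{sec:stab} to prove (iii), and in Section~\ref{sec:appl} at low temperature and for the van der Waals chain.

\section{Model and main results}\label{sec:model}

\subsection{Model}
A configuration is a set $X\subset\R$ of atoms at mutual distances larger than $1$. Intervals are half-open unless stated otherwise, and the \emph{density} of an interval $I$ is $|X\cap I|/|I|$. On finite configurations we use the measure $\mathrm{d}X=\sum_n\frac1{n!}\mathrm{d}x_1\cdots\mathrm{d}x_n$. All pairs interact, so the energy is $U(X)=\sum_{x<y}v(y-x)$. For $\beta>0$ and $\mu\in\R$ put
\[
\Xi_L=\int_{X\subset[0,L)}\e^{-\beta U(X)+\mu|X|}\dd X,\qquad p(\beta,\mu)=\lim_{L\to\infty}\frac1L\log\Xi_L .
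\]
The pressure $p$ is finite, nonnegative and jointly convex \cite{Rue69}. Let $\rho_-\le\rho_+$ be its left and right derivatives in $\mu$. We say that there is a \emph{transition} at $(\beta,\mu)$ if $\rho_-<\rho_+$, and then set
\[
\theta=\beta c\,(\rho_+-\rho_-)^2 .
\]
Equivalently, the canonical free energy is affine on $[\rho_-,\rho_+]$, and the stress--strain curve of the chain has a plateau for mean spacings between $1/\rho_+$ and $1/\rho_-$.

\subsection{Assumptions}
The following is assumed throughout.

\begin{assumption}\label{ass}
The potential $v$ is $+\infty$ on $[0,1]$, and it is real-valued, continuous and bounded below on $(1,\infty)$. There are $c,\tau>0$ and an integer $R\ge2$ such that $v$ is nondecreasing on $[R,\infty)$ and $v(r)=-c/r^2+O(r^{-2-\tau})$ as $r\to\infty$.
\end{assumption}

In particular $v\le0$ on $[R,\infty)$. An example is the Lennard-Jones type potential $(\sigma/r)^4-2(\sigma/r)^2$ with a hard core. We need no convexity and no information about ground states.

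\subsection{Results}

\begin{theorem}[Thouless inequality]\label{thm:thouless}
Every transition satisfies $\theta\ge2$.
\end{theorem}

\begin{theorem}[Condensation]\label{thm:low}
There is $\rho_0>0$ with the following property. For every $\rho\in(0,\rho_0)$ and all sufficiently large $\beta$, there is a transition with $\rho_-<\rho$ and $\rho_+\ge\rho_0$.
\end{theorem}

\begin{theorem}[Stability]\label{thm:stab}
Suppose there is a transition at $(\beta_0,\mu_0)$ with $2<\theta<4$. Then for every $\beta$ close to $\beta_0$ there is a transition at some $(\beta,\mu(\beta))$. As $\beta\to\beta_0$, the point $\mu(\beta)$ and the two densities converge to their values at $\beta_0$.
\end{theorem}

\begin{cor}\label{cor:end}
There is a smallest inverse temperature $\beta_{\rm c}\in[2/c,\infty)$ at which a transition occurs. Every transition at $\beta_{\rm c}$ has $\theta=2$ or $\theta\ge4$.
\end{cor}

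The \emph{van der Waals chain} is given by
\begin{equation}\label{eq:vdw}
v_\gamma(r)=-\alpha\gamma\,\e^{-\gamma r}-\frac{c}{(r+\gamma^{-1})^2},\qquad r>1,
\end{equation}
with fixed $\alpha,c>0$ and a small parameter $\gamma>0$. For $c=0$ this is the model of \cite{KUH63}. As $\gamma\to0$, the free energy times $\beta$ converges to the convex envelope of
\begin{equation}\label{eq:mf}
\rho\log\frac{\rho}{1-\rho}-\rho-\beta\alpha\rho^2 .
\end{equation}
Let $\Delta_{\rm vdW}(\beta)$ be the density jump given by this Maxwell construction. It vanishes for $\beta\alpha\le27/8$ and then increases continuously to $1$. So there is a unique $\beta^*$ with $\beta^*c\,\Delta_{\rm vdW}(\beta^*)^2=2$.

\begin{theorem}[Universal jump]\label{thm:vdw}
For the potential \eqref{eq:vdw}, $\beta_{\rm c}\to\beta^*$ as $\gamma\to0$. For every sufficiently small $\gamma>0$ there is exactly one transition at $\beta_{\rm c}$, and it satisfies
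\[
\rho_+-\rho_-=\sqrt{\frac{2}{\beta_{\rm c}\,c}} .
\]
\end{theorem}

Thus the van der Waals coexistence region is cut off strictly below its critical temperature. The last identity holds at fixed $\gamma$, not just in the limit. It also shows that the constant in Theorem~\ref{thm:thouless} is attained.

\section{Proof ingredients and heuristics}\label{sec:ingr}

\subsection{Pressure and Gibbs measures}
We recall some standard facts \cite{Rue69,Rue70,Geo95}. The densities $\rho_\pm$ tend to $0$ as $\mu\to-\infty$ and to $1$ as $\mu\to\infty$, locally uniformly in $\beta$. By convexity, if pressures $p_n$ converge to $p$ and $(\beta_n,\mu_n)\to(\beta,\mu)$, then
\begin{equation}\label{eq:usc}
\rho_-\le\liminf\rho_{-,n}\le\limsup\rho_{+,n}\le\rho_+ .
\end{equation}
For each $(\beta,\mu)$ there are translation invariant ergodic Gibbs measures $\nu_\pm$ with intensities $\rho_\pm$.

Let $\G_I(\cdot\mid\omega)$ be the Gibbs distribution in $I$ given the configuration $\omega$ outside $I$. The interaction with $\omega$ is at least $-O(\log|I|)$. The partition function is at least $\Xi_{|I|-2R}$, because $v\le0$ beyond $R$. Hence, uniformly in $\omega$,
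\begin{equation}\label{eq:dlr}
\G_I(\mathrm{d}X\mid\omega)\le\e^{-\beta U(X)+\mu|X|-p|I|+o(|I|)}\dd X .
\end{equation}
By an exponential Chebyshev inequality, for each $\eta>0$ there is $c_\eta>0$ such that for all long $I$ and all $\omega$,
\begin{equation}\label{eq:ld}
\G_I\bigl(\text{density of }I\notin[\rho_--\eta,\rho_++\eta]\bigm|\omega\bigr)\le\e^{-c_\eta|I|}.
\end{equation}

\subsection{Flatness}
The counting function $N_X$ is defined up to a constant by $N_X(s')-N_X(s)=|X\cap[s,s')|$. It is within $1$ of a $1$-Lipschitz function, and so is a difference $N_X-N_Y$. For a function $F$ and a compact interval $Q$ put
\[
\osc_F(Q)=|Q|^{-1}\inf_{\ell\text{ affine}}\ \sup_Q|F-\ell| .
\]
Jones's estimate for Lipschitz graphs \cite{Jon90} (see also \cite{Dor85}) says that for $1$-Lipschitz $F$ and every interval $I$,
\begin{equation}\label{eq:jones}
\int_I\ \sum_{1\le2^j\le|I|}\osc_F([x-2^j,x+2^j])^2\dd x\le C|I|,
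\end{equation}
with a numerical constant $C$. A bounded change of $F$ changes the $j$-th oscillation by $O(2^{-j})$. So \eqref{eq:jones} also holds for $N_X$ and $N_X-N_Y$.

A point $x$ is \emph{$M$-regular to the right} if
\begin{equation}\label{eq:reg}
\sum_{1\le2^j\le M}\osc_{N_X}([x,x+2^j])^2\le\sqrt{\log M},
\end{equation}
and similarly to the left. An end of an interval is $M$-regular if it is $M$-regular towards the inside. By \eqref{eq:jones}, in any interval of length $M$ all but a fraction $O((\log M)^{-1/2})$ of the points are $M$-regular in both directions.

\subsection{A gas of walls}
This subsection is heuristic. A sharp wall between the two phases, at distance $L$ from the next one, costs $\frac\theta2\log L$ and has about $L$ possible positions. Its weight is therefore of order $L^{1-\theta/2}$. For $\theta<2$ walls proliferate. For $\theta>2$ they become rarer with each scale, provided they are rare at one scale. The last condition is open in the parameters, so coexistence should end at $\theta=2$.

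The gap in this reasoning is that walls need not be sharp. A wall might be a cascade of smaller walls, or contain a thick layer of intermediate density. Here the condition $\theta<4$ enters. It puts every intermediate density at distance $d<(\beta c)^{-1/2}$ from one of the two phases. Exchanging a segment with a sample of that phase costs $\beta cd^2\log L$ per cut, which is less than the entropy $\log L$ of the cut. So any such structure would also be visible in a pure phase, and there the ergodic theorem forbids it.

\section{Mirror weights}\label{sec:weights}

In this section and the next, constants implicit in $O(\cdot)$ are numerical.

\subsection{Cutting and gluing}
Put $\kappa=\beta c$ and $b=1+\kappa$. Fix $A\ge0$ and $\gamma\in(0,1]$; we take $A=0$ and $\gamma=1$ everywhere except in Section~\ref{sec:vdw}. Define
\[
m(\mathrm{d}t)=\kappa\frac{\mathrm{d}t}{t}+\frac A\gamma\delta_\gamma(\mathrm{d}t),\qquad
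J(r)=\int_0^\infty t^2\e^{-t(r+2)}m(\mathrm{d}t)=\frac{\kappa}{(r+2)^2}+A\gamma\e^{-\gamma(r+2)},
\]
and write $\beta v=\phi-J$ and $\|f\|^2=\int f^2\dd m$. Let $B$ be any number with
\[
B\ge b+\log\tfrac1\gamma+R(\kappa+A+p)+\sum_{n\ge1}(n+1)\sup_{r\ge n}\max\{-\phi(r),0\}+\sum_{n\ge R}(n+1)\sup_{r\ge n}|\phi(r)| .
\]
At most $n+1$ pairs with distance in $[n,n+1)$ straddle a given point. So the last two sums control the $\phi$-interaction across a point.

For $X\subset I=[u,u')$, let $\varrho^\lt_X(s)$ and $\varrho^\rt_X(s)$ be the densities of $[u,u+s)$ and $[u'-s,u')$. Define the \emph{profiles}
\[
f^\lt_X(t)=t\sum_{x\in X}\e^{-t(x-u+1)},\qquad f^\rt_X(t)=t\sum_{x\in X}\e^{-t(u'-x+1)} .
\]
They lie between $0$ and $t/(\e^t-1)\le1$. The \emph{mirror weight} on $I$ is the measure $W_I(\mathrm{d}X)=\e^{-H_I(X)}\mathrm{d}X$, where
\[
H_I(X)=\beta U(X)-\mu|X|+p|I|-\tfrac12\|f_X^\lt\|^2-\tfrac12\|f_X^\rt\|^2 .
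\]
The last two terms are half the attraction between $X$ and its two mirror images. Note that $W_I$ is normalized with the true pressure.

A profile is an average of the corresponding densities:
\[
f(t)=\int_0^\infty\tilde\varrho(s)\,(ts)^2\e^{-ts}\,\frac{\mathrm{d}s}{s},
\]
where $0\le\tilde\varrho\le1$, $\tilde\varrho=0$ on $(0,1)$, and $\tilde\varrho(s)=\varrho(s)+O(1/s)$ for $s\ge1$. The kernel has integral $1$ both in $\mathrm{d}s/s$ and in $\mathrm{d}t/t$. This has two consequences. First, for $1\le s_1\le s_2\le|I|$,
\begin{equation}\label{eq:lin}
\int_{1/s_2}^{1/s_1}f(t)\frac{\mathrm{d}t}t=\int_{s_1}^{s_2}\varrho(s)\frac{\mathrm{d}s}s+O(1).
\end{equation}
Second, by Jensen's inequality, any two ends of configurations on intervals with lengths in $[L,2L]$ satisfy
\begin{equation}\label{eq:norm}
\|f-f'\|^2\le\kappa\int_1^L(\varrho-\varrho')^2\frac{\mathrm{d}s}s+O(\kappa)+\frac A\gamma\bigl(f(\gamma)-f'(\gamma)\bigr)^2 .
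\end{equation}

\begin{lemma}\label{lem:cut}
\emph{(a) Cutting.} Let $I$ be the union of adjacent intervals $I_1,I_2$, in this order, and put $X_j=X\cap I_j$ and $\ell=\min|I_j|$. For $1\le s_1\le s_2\le\ell$ and $|\Delta|\le2$,
\begin{multline*}
H_I(X)\ge H_{I_1}(X_1)+H_{I_2}(X_2)\\
+\kappa\int_{s_1}^{s_2}\Bigl(\Delta(\varrho^\rt_{X_1}-\varrho^\lt_{X_2})-\frac{\Delta^2}2\Bigr)\frac{\mathrm{d}s}s-O\Bigl(B+\frac A\gamma\e^{-\gamma\ell}\Bigr).
\end{multline*}

\emph{(b) Gluing.} Place $X_j\subset I_j$, $j=1,\dots,n$, in a row separated by gaps of length $R$. Let $X$ be the result and $L$ its total length. Then
\begin{multline*}
\beta U(X)-\mu|X|+pL\le\sum_{j=1}^nH_{I_j}(X_j)+\frac12\sum_{j=1}^{n-1}\|f^\rt_{X_j}-f^\lt_{X_{j+1}}\|^2\\
+\tfrac12\|f^\lt_{X_1}\|^2+\tfrac12\|f^\rt_{X_n}\|^2+O(Bn).
\end{multline*}
\end{lemma}

The error in (a) is $O(B)$ if $\ell\ge\gamma^{-2}$. With $\Delta=0$, part (a) says that the weights are submultiplicative.

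\begin{proof}
(a) Let $l_j,r_j$ be the profiles of $X_j$ and $e_j=\e^{-t|I_j|}$. The pairs across the cut contribute at least $-B-\int r_1l_2\dd m$. The profiles of $X$ are $l_1+e_1l_2$ and $r_2+e_2r_1$. Therefore $H_I-H_{I_1}-H_{I_2}\ge-B+\int g\dd m$, where
\[
g=\tfrac12(r_1-l_2)^2-e_1l_1l_2-\tfrac12e_1^2l_2^2-e_2r_1r_2-\tfrac12e_2^2r_1^2\ \ge\ \tfrac12(r_1-l_2)^2-3\e^{-t\ell}.
\]
We use this bound for the atom of $m$ and for $t\ge1/\ell$. For $t<1/\ell$ suppose, by symmetry, that $|I_1|=\ell$. Then $l_1,r_1\le2t\ell$, and so $g\ge-O(t\ell)$. Finally, on $[1/s_2,1/s_1]$ use $\frac12y^2\ge\Delta y-\frac12\Delta^2$ and \eqref{eq:lin}.

(b) The $\phi$-interaction between different pieces is at most $Bn$. Drop the attraction $J$ between pieces that are not adjacent. Between adjacent pieces it equals $\int\e^{-tR}f^\rt_{X_j}f^\lt_{X_{j+1}}\dd m$, which is at least $\int f^\rt_{X_j}f^\lt_{X_{j+1}}\dd m-O(B)$. Now complete the square.
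\end{proof}

\subsection{Upper and lower bounds}
We say that a family of density functions $\varrho$ has \emph{cost at most $\chi$} on $[s_1,s_2]$ if it can be split into $n$ classes such that
\[
\log n+\frac\kappa2\int_{s_1}^{s_2}(\varrho-\varrho')^2\frac{\mathrm{d}s}s\le\chi
\]
whenever $\varrho,\varrho'$ belong to the same class. Costs on adjacent ranges add.

\begin{lemma}\label{lem:upper}
Let $E$ be an event on $I$, $|I|\ge1$, whose left and right density functions have costs at most $\chi_\lt$ and $\chi_\rt$ on $[1,|I|]$. Then $W_I(E)\le\exp(\chi_\lt+\chi_\rt+O(B))$. Moreover:
\begin{enumerate}
\item[(i)] Every family has cost $O(\sqrt b\log(s_2/s_1)+b)$ on $[s_1,s_2]$.
\item[(ii)] Let $M\ge3$. The ends that satisfy \eqref{eq:reg}, even with $2\sqrt{\log M}$ on the right, have cost $O(b(\log M)^{9/10})$ on $[1,M]$.
\item[(iii)] For a fixed number $\rho$, the functions with $\int_{s_1}^{s_2}(\varrho-\rho)^2\frac{\mathrm{d}s}s\le z$ have cost at most $2\kappa z$.
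\end{enumerate}
In particular, the total mass of $W_I$ is at most $\e^{O(B)}|I|^K$ with $K=O(\sqrt b)$.
\end{lemma}

\begin{proof}
Split $E$ according to the classes of both ends and to the values $f^\lt(\gamma),f^\rt(\gamma)$ up to precision $\sqrt\gamma$. The latter multiplies the number of parts by $\e^{O(B)}$. Let $E'$ be one part. Glue $n$ configurations from $E'$, reflecting every second one. Each junction then joins two left ends or two right ends. Lemma~\ref{lem:cut}(b) and \eqref{eq:norm} give
\[
W_I(E')^n\le\e^{-pL}\,\Xi_L\,\exp\bigl(n(z+O(B))+o(n)\bigr),
\]
where $z$ is the sum over both ends of the supremum of $\frac\kappa2\int(\varrho-\varrho')^2\frac{\mathrm{d}s}s$ in $E'$. Since $\e^{-pL}\Xi_L=\e^{o(n)}$, we get $W_I(E')\le\e^{z+O(B)}$. Summing over the parts proves the first claim.

For (i), let $h=\lceil b^{1/4}\rceil$ and record $\varrho$ with precision $1/h$ at the points $s_1\e^{j/h}$. Then $\log n=O(h^2(1+\log(s_2/s_1)))$. Within a class, $|\varrho-\varrho'|=O(1/h+1/s)$.

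For (ii), let $T=\log M$ and $h=\lceil T^{1/8}\rceil$. On $[2^{j-1},2^j]$ the function $\varrho$ varies by $O(o_j)$, where $o_j$ is the $j$-th oscillation in \eqref{eq:reg}. Split the octaves into groups of $h$ consecutive ones, and record $\varrho$ with precision $1/h$ at the start of each group. Within a group, the squared deviation of $\varrho$ from its initial value is $O(h\sum o_j^2)$, the sum running over the group. Hence $\log n=O(h^{-1}T\log(2h))$, and the integral is $O(T/h^2+h^2\sqrt T)$. Both are $O(T^{9/10})$.

For (iii), use a single class.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\nu$ be a translation invariant Gibbs measure and $|I|\ge\gamma^{-2}$. If an event $E$ on $I$ has $\nu(E)\ge1-\eps$ with $\eps\le1/4$, then $W_I(E)\ge\e^{-O(B)}|I|^{-4K\eps}$.
\end{lemma}

\begin{proof}
We may assume $W_I(E)\le1$. Let $\Lambda$ consist of $n$ consecutive translates of $I$. With probability at least $1/2$, the translated event fails in at most $2\eps n$ of them. By \eqref{eq:dlr}, the law of $X\cap\Lambda$ is at most $\e^{o(n)}W_\Lambda$. Cutting $\Lambda$ into its $n$ pieces gives
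\[
\tfrac12\le\e^{o(n)+O(Bn)}\,2^n\,W_I(E)^{(1-2\eps)n}\,|I|^{2K\eps n}.
\]
Take $n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:thouless}}
Let $\Delta=\rho_+-\rho_-$, $0<\delta<\Delta/2$, and let $\eps>0$ be small. Let $E_\pm(L')$ be the event on $[0,L')$ that both $\varrho^\lt(s)$ and $\varrho^\rt(s)$ are within $\delta$ of $\rho_\pm$ for all $s\in[\ell,L']$. By the ergodic theorem we can fix $\ell\ge1$ such that $\nu_\pm(E_\pm(L'))\ge1-\eps$ for all $L'\geq\ell$.

For large $L$ let $\mathcal L=\{L+j(\ell+R):j=0,1,\dots\}\cap[L,2L]$. Glue $n$ configurations taken alternately from $E_+(L_j)$ and $E_-(L_j)$, with $L_j\in\mathcal L$.

Two different sequences $(L_j)$ and $(L_j')$ with the same total length produce disjoint sets of configurations. Indeed, let $j$ be the first index at which they differ, say $L_j<L_j'$; then $j<n$. There is an interval of length $L_j'-L_j-R\in[\ell,L]$ that begins piece $j+1$ in the first reading and ends piece $j$ in the second. Its density cannot be within $\delta$ of both $\rho_+$ and $\rho_-$.

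There are at most $n|\mathcal L|$ total lengths $\Lambda$, and $\e^{-p\Lambda}\Xi_\Lambda=\e^{o(n)}$ for each of them. Lemma~\ref{lem:cut}(b), \eqref{eq:norm} and Lemma~\ref{lem:lower} therefore give
\[
\Bigl(C^{-1}\,|\mathcal L|\,L^{-4K\eps}\,L^{-\frac\kappa2(\Delta+2\delta)^2}\Bigr)^n\le\e^{o(n)},
\]
with $C$ independent of $L$ and $n$. Let $n\to\infty$ and then $L\to\infty$. We obtain $1-4K\eps\le\frac\kappa2(\Delta+2\delta)^2$. Since $\eps$ and $\delta$ are arbitrarily small, $\kappa\Delta^2\ge2$. \qed

\section{A finite-size criterion}\label{sec:crit}

For $D\subset\R$, let $\mathcal M(I,M,D)$ be the event on $I$ that both ends are $M$-regular and that some interval of length $M$ in $I$ has density outside $D$.

\begin{prop}\label{prop:crit}
There are numerical constants $C_1,\eps_0>0$, and for each $\eps\in(0,\eps_0)$ a number $M_*(\eps)$, such that the following holds. Let $D_-,D_+\subset[0,2]$ be closed intervals of length at most $w$, with $D_+$ to the right of $D_-$ at distance $\Delta$. Put $D=D_-\cup D_+$ and let $M_0\ge\max\{M_*,\gamma^{-2}\}$. Assume that
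\begin{enumerate}
\item[(i)] $\frac12\kappa\Delta^2\ge1+C_1\min\{\sqrt b,\kappa w^2\}+3\eps b$;
\item[(ii)] $B\le\eps^4b\log M_0$;
\item[(iii)] $W_I(\mathcal M(I,M_0,D))\le M_0^{-\eps b}$ whenever $M_0\le|I|\le8M_0$.
\end{enumerate}
Then both $\rho_-$ and $\rho_+$ are within $\eps^2$ of $D$.

If the assumptions hold for all $\mu\in[\mu_1,\mu_2]$, and the midpoint of the gap lies strictly between $\rho_+(\mu_1)$ and $\rho_-(\mu_2)$, then there is a transition in $[\mu_1,\mu_2]$ with $\rho_\pm$ within $\eps^2$ of $D_\pm$.
\end{prop}

\begin{proof}
By (i), $\Delta^2\ge6\eps$, so the gap is much wider than $\eps^2$. The second statement follows from the first by monotonicity of the density in $\mu$.

Put $\lambda_k=M_k^{\eps^2}$ and $M_{k+1}=\lambda_kM_k$. Let $D_\pm^k$ be the closed $\delta_k$-neighborhood of $D_\pm$, where $\delta_0=0$ and $\delta_{k+1}=\delta_k+1/\log\lambda_k$. If $M_*$ is large, then $\delta_k\le\eps^2/2$ for all $k$. With $D^k=D^k_-\cup D^k_+$, we claim that
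\begin{equation}\label{eq:ind}
W_I(\mathcal M(I,M_k,D^k))\le M_k^{-\eps b}\qquad\text{whenever }M_k\le|I|\le8M_k .
\end{equation}
This suffices. If $\rho_\pm$ were farther than $\eps^2$ from $D$, then the $\nu_\pm$-probability of $\mathcal M([0,M_k),M_k,D^k)$ would tend to $1$, by the ergodic theorem and \eqref{eq:jones}. Lemma~\ref{lem:lower} would then contradict \eqref{eq:ind}.

Assume \eqref{eq:ind} for $k$, and write $M=M_k$ and $\lambda=\lambda_k$. By (ii) and for large $M_*$, each of the factors
\[
\e^{O(B)},\qquad\e^{O(b(\log M)^{9/10})},\qquad(\log\lambda)^{O(b)}
\]
is $\lambda^{O(\eps^2b)}$. Let $I=[0,L)$ with $\lambda M\le L\le8\lambda M$, and let $X\in\mathcal M(I,\lambda M,D^{k+1})$. The ends of $I$ satisfy \eqref{eq:reg} at scale $M$ with the bound $2\sqrt{\log M}$.

Put $Q_i=[iM,(i+1)M)$. Call $i\in[2,L/M-5]$ \emph{bad} if some interval of length $M$ starting in $Q_i$ has density outside $D^k$. We shall cut $I$ only at points that are $M$-regular in both directions, and these fill at least half of each $Q_i$. The existence of such a point in $Q_i$ can therefore be written as
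\[
1\le\frac2M\int_{Q_i}\mathbf 1\{x\text{ is regular}\}\dd x .
\]
So choosing a cut in a given $Q_i$ costs only a factor $2$.

\emph{Case 1: there are bad indices $i,i'$ with $i'\ge i+5$.} Cut in $Q_{i-1}$, $Q_{i+2}$, $Q_{i'-1}$ and $Q_{i'+2}$. All five pieces have length at least $M$, and \eqref{eq:ind} applies to two of them. For the other three use Lemma~\ref{lem:upper}, with (ii) on $[1,M]$ and (i) on the larger scales. There are $O(\lambda^2)$ choices of $i,i'$. The total weight of this case is at most
\[
\lambda^{O(b)}M^{-2\eps b}=M^{-2\eps b+O(\eps^2b)}\le\tfrac12(\lambda M)^{-\eps b}.
\]

\emph{Case 2: all bad indices lie in $[i,i+4]$ for some $i$.} As an interval of length $M$ slides, its density moves in steps of $1/M$ and cannot jump over the gap. Hence there are signs $\sigma,\sigma'$ with the following property. Every interval of length $s$ in $[0,(i+7)M)\cap I$ has density within $O(M/s)$ of $D^k_\sigma$, and every such interval in $[(i-1)M,L)$ has density within $O(M/s)$ of $D^k_{\sigma'}$.

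On the other hand, some interval of length $\lambda M$ has density farther than $1/\log\lambda$ from $D^k$. This forces three things: a bad index exists, and we take $i$ to be the first one; $\sigma\ne\sigma'$; and both $iM$ and $L-iM$ are at least $\lambda M/(10\log\lambda)$.

Cut first in $Q_{i+6}$. Apply Lemma~\ref{lem:cut}(a) with $s_1=M$, $s_2=\lambda M/(20\log\lambda)$ and with $\pm(\Delta-\eps^2)$ in place of $\Delta$. This gains a factor $\lambda^{-\kappa\Delta^2/2+O(\eps^2b)}$. Then cut in $Q_{i-1}$. The middle piece is covered by \eqref{eq:ind}. For the outer pieces use Lemma~\ref{lem:upper}, with (ii) on $[1,M]$ and the better of (i) and (iii) on the larger scales. Their weights multiply to at most $\lambda^{C_1\min\{\sqrt b,\kappa w^2\}+O(\eps^2b)}$ for a numerical constant $C_1$. There are $O(\lambda)$ choices of $i,\sigma,\sigma'$. By assumption (i), the total weight of this case is at most
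\[
\lambda^{-3\eps b+O(\eps^2b)}M^{-\eps b}\le\tfrac12(\lambda M)^{-\eps b}.
\]
Adding the two cases gives \eqref{eq:ind} for $k+1$.
\end{proof}

\section{Stability of coexistence}\label{sec:stab}

In this section constants may depend on $v,\beta,\mu$ and on the other fixed parameters, but not on the length scales $L,L',M$.

\subsection{The entropy of a corner}
Exchanging two configurations to the right of a point $x$ flips the sign of their difference there. If the difference was flat around $x$, its counting function acquires a corner at $x$. The next lemma says that a function cannot have many corners of high energy.

Let $F$ satisfy $|F(s)-F(s')|\le|s-s'|+1$, and let $L'\ge1$. Define the unfolded function $F_x(s)=\operatorname{sgn}(s-x)\,(F(s)-F(x))$. We call $x$ a \emph{$(\Gamma,d)$-corner} of $F$ if
\begin{gather}
\sum_{1\le2^j\le L'}\osc_{F_x}([x-2^j,x+2^j])^2\le\Gamma,\label{eq:c1}\\
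|F(x+s)-F(x)|\le ds+\Gamma\qquad\text{for }0\le s\le L'.\label{eq:c2}
\end{gather}
Its energy is
\[
e_F(x)=\frac\kappa2\int_1^{L'}\Bigl[(F(x+s)-F(x))^2+(F(x-s)-F(x))^2\Bigr]\frac{\mathrm{d}s}{s^3}.
\]

\begin{lemma}\label{lem:corner}
If $\kappa d^2<1$, there is $C=C(\kappa,d,\Gamma)$ such that for every interval $I$ with $|I|\ge L'$,
\[
\int_I\mathbf 1\{x\text{ is a }(\Gamma,d)\text{-corner of }F\}\,\e^{e_F(x)}\dd x\le C|I| .
\]
\end{lemma}

\begin{proof}
Choose $\lambda>\kappa$ and $d_1>d$ with $q=\lambda d_1^2<1$. Choose $\zeta\in(0,1/8]$ with $\kappa'=\kappa(1+\zeta)^2<\lambda$. Finally choose a power $N$ of $2$ so large that
\begin{equation}\label{eq:N}
\eps_N:=4N^{q-1}/d_1^2\le(\lambda-\kappa')(\log N)/32 .
\end{equation}
Let $N^n\le L'<N^{n+1}$. It suffices to treat the case that $I$ is an $N$-adic cell of length $N^n$.

Let $x$ be a corner, $1\le j\le n$ and $u=N^j$. Put
\[
d_j=\frac{F(x+u)-F(x)}u,\qquad o_j=8\osc_{F_x}([x-u,x+u]).
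\]
Then $\sum_jo_j^2\le64\Gamma$, and
\begin{equation}\label{eq:V}
\bigl|F(s)-F(x)-d_j|s-x|\bigr|\le o_ju\qquad\text{for }|s-x|\le u .
\end{equation}
Call $x$ \emph{calm at level $j$} if $0<|d_j|\le d_1$ and $No_j\le\zeta|d_j|$. By \eqref{eq:c2}, only boundedly many levels have $|d_j|>d_1$. At the other levels that are not calm, $|d_j|\le No_j/\zeta$. So the levels that are not calm contribute $O(1)$ to $\sum_jd_j^2$. Using \eqref{eq:V} for $u/N\le|s-x|\le u$, we obtain
\begin{equation}\label{eq:ecalm}
e_F(x)\le\kappa\log N\sum_j(|d_j|+No_j)^2+O(1)\le\kappa'\log N\sum_{j\text{ calm}}d_j^2+O(1).
\end{equation}

Now let $Q$ be an $N$-adic cell of length $u=N^j$. Suppose $x,x'\in Q$ are corners that are calm at level $j$, with slopes $d_j,d_j'$ of the same sign. Adding \eqref{eq:V} for $x$ at $s=x'$ and for $x'$ at $s=x$ gives
\[
|d_j+d_j'|\,|x-x'|\le(o_j+o_j')u\le\zeta|d_j+d_j'|\,u/N .
\]
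Hence the calm corners in $Q$ lie in at most four of its $N$ subcells. Let $h(Q)\le d_1$ be the supremum of $|d_j|$ over these corners, with $h(Q)=0$ if there are none. Define $Y_j$ on $Q$ to be $\lambda h(Q)^2\log N$ on the subcells that contain a calm corner, and $0$ elsewhere. By convexity, the mean of $\e^{Y_j}$ over $Q$ is at most
\[
1+\tfrac4N\bigl(N^{\lambda h(Q)^2}-1\bigr)\le\exp\bigl(\eps_Nh(Q)^2\bigr).
\]
Let $Q_j(x)$ be the cell of length $N^j$ that contains $x$. Averaging successively over the levels $j=1,\dots,n$ yields
\begin{equation}\label{eq:super}
\int_I\exp\Bigl(\sum_j\bigl[Y_j(x)-\eps_Nh(Q_j(x))^2\bigr]\Bigr)\dd x\le|I| .
\end{equation}

It remains to compare the exponents. If $x'\in Q$ is calm, then \eqref{eq:V} at the far endpoint of $Q$ shows that $F$ oscillates by at least $|d_j'|u/4$ on $\overline Q$. For any corner $x\in Q$, \eqref{eq:V} bounds this oscillation by $(|d_j|+2o_j)u$. Thus $h(Q_j(x))\le4(|d_j|+2o_j)$, and
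\[
\sum_jh(Q_j(x))^2\le32\sum_{j\text{ calm}}d_j^2+O(1).
\]
Also $Y_j(x)\ge\lambda d_j^2\log N$ at calm levels. By \eqref{eq:N} and \eqref{eq:ecalm}, the exponent in \eqref{eq:super} is at least $e_F(x)-O(1)$ at every corner $x$.
\end{proof}

\subsection{Domination by the pure phases}
From now on we fix a transition with $\theta<4$. Put $\Delta=\rho_+-\rho_-$ and $\rho_*=\frac12(\rho_++\rho_-)$. An interval is \emph{high} if its density is at least $\rho_*$, and \emph{low} otherwise.

\begin{lemma}\label{lem:dom}
For all $\Lambda\ge1$ and $\eps>0$ there is $C$ such that the following holds for large $L$. Let $I$ be the union of adjacent intervals $I_1,I_0,I_2$, in this order, with $|I_1|=|I_2|=L\le|I_0|\le\Lambda L$. Then for every event $E$ on $I_0$ and every boundary condition $\omega$,
\[
\G_I(E\cap\{I_1,I_2\text{ are high}\}\mid\omega)\le C\nu_+(E)+\eps .
\]
The same holds with ``low'' and $\nu_-$.
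\end{lemma}

\begin{proof}
We prove the first statement; the second follows by reversing all density inequalities. Since $\theta<4$, we can choose $\eta\in(0,1/2)$ such that $d=\Delta/2+2\eta$ satisfies $\kappa d^2<1$. Put $L'=\eta L/24$. Under $\P$, let $X$ have law $\G_I(\cdot\mid\omega)$ and equal $\omega$ outside $I$, and let $Y$ be an independent sample of $\nu_+$. Put $F=N_X-N_Y$. Call $x\in I_1\cup I_2$ \emph{$\Gamma$-good} if it is at distance at least $L'$ from the ends of its interval and satisfies \eqref{eq:c2} and \eqref{eq:c1}, the latter with $F$ in place of $F_x$.

\emph{Step 1: there are many good points.} Suppose $I_1$ is high. Let $\tilde N$ be a $1$-Lipschitz function within $1$ of $N_X$. The function $g(s)=\tilde N(s)-(\rho_*-\eta)s$ is $2$-Lipschitz and increases by at least $\eta L-2$ across $I_1$. Consider the points $x\in I_1$ with $g(s)\ge g(x)$ for all $s\ge x$ in $I_1$. Their image under $g$ covers an interval of that length, so they form a set of measure at least $\eta L/3=8L'$. Discard those within $L'$ of the ends. For the others,
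\[
|X\cap[x,x+s)|\ge(\rho_*-\eta)s-2\qquad\text{for }0\le s\le L' .
\]
Such a point is $\Gamma$-good, for $\Gamma\ge3$, if it also satisfies the following three conditions:
\begin{itemize}
\item the bound \eqref{eq:c1} for $F$;
\item $|X\cap[x,x+s)|\le(\rho_++\eta)s+\Gamma/3$ for $0\le s\le L'$;
\item $\bigl||Y\cap[x,x+s)|-\rho_+s\bigr|\le\eta s+\Gamma/3$ for $0\le s\le L'$.
\end{itemize}
The expected fraction of points violating these conditions tends to $0$ as $\Gamma\to\infty$, uniformly in $L$ and $\omega$. This follows from \eqref{eq:jones}, from \eqref{eq:ld}, and from the ergodic theorem, respectively. The same applies to $I_2$. So we can fix $\Gamma$ such that, outside an event of probability $\eps$, each of $I_1,I_2$ that is high contains a set of good points of measure at least $L'$. The probability in the lemma is therefore at most
\begin{equation}\label{eq:avg}
\eps+\frac{C}{L^2}\int_{I_1}\int_{I_2}\P(X\in E,\ x\text{ and }y\text{ are }\Gamma\text{-good})\dd y\dd x .
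\end{equation}

\emph{Step 2: the exchange.} Fix $x$ and $y$. Deleting the atoms of $X$ and $Y$ within distance $R$ of $x$ and $y$ changes $F$ by a bounded amount. It keeps $x,y$ $\Gamma'$-good for some constant $\Gamma'$, and it does not affect $E$. Given the remaining atoms, these two neighborhoods are empty with probability bounded below, by the Gibbs property. So at the cost of a constant factor, and with $\Gamma'$ in place of $\Gamma$, we may add to the event in \eqref{eq:avg} the condition that they are empty.

On this event, exchange $X$ and $Y$ on $[x,y)$. The exchange preserves the hard core, the measure $\mathrm{d}X\,\mathrm{d}Y$ and the total number of atoms. Let $\xi$ be the signed counting measure of $X$ minus that of $Y$ before the exchange. The total energy times $\beta$ increases by
\[
\int_{[x,y)}\int_{\R\setminus[x,y)}(J-\phi)(|s-s'|)\,\xi(\mathrm{d}s')\,\xi(\mathrm{d}s).
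\]
The term with $\phi$ is $O(1)$, since all distances involved are at least $R$. The pairs that do not lie within $L'$ of the same cut contribute $O(1)$ to the term with $J$, because $y-x=O(L')$. The pairs within $L'$ of $x$ contribute an inner product in $L^2(m)$ of two differences of profiles. By \eqref{eq:norm} it is at most $e_F(x)+O(1)$. The same holds at $y$.

Let $F'$ be the difference of the counting functions after the exchange. Within distance $L'$ of $x$ we have $F'_x=-(F-F(x))$, and within distance $L'$ of $y$ we have $F'_y=F-F(y)$. So $x$ and $y$ are $(\Gamma',d)$-corners of $F'$, with unchanged energies. Moreover $E$ now holds for the second configuration. Both configurations have the Gibbs law in $I$ given the outside, so a change of variables bounds the probability in \eqref{eq:avg} by
\[
C\,\E\Bigl[\mathbf 1\{Y\in E\}\,\mathbf 1\{x,y\text{ are }(\Gamma',d)\text{-corners of }F\}\,\e^{e_F(x)+e_F(y)}\Bigr].
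\]
Integrate over $x$ and $y$ inside the expectation, and apply Lemma~\ref{lem:corner} twice.
\end{proof}

\subsection{Walls are sharp}
For $0<w<\Delta$ let $D_\pm=\{\rho\in[0,2]:|\rho-\rho_\pm|\le w/2\}$ and $D=D_-\cup D_+$.

\begin{prop}\label{prop:wall}
Let $2<\theta<4$ and $\sigma<\theta/2-1$. For all large $M$ and $M\le|I|\le8M$,
\[
W_I(\mathcal M(I,M,D))\le M^{-\sigma}.
\]
\end{prop}

\begin{proof}
Let $\delta>0$ be small and put $\pi(\rho)=\dist(\rho,\{\rho_-,\rho_+\})$. The constants $C$ below do not depend on $\delta$.

\emph{Step 1: every point sees a pure phase at most scales.} Fix a large integer $\Lambda$. Divide $[z+L,z+\Lambda L)$ into cells of length $L$. Call this region \emph{orderly} if every cell lying between two high cells has density within $\delta$ of $\rho_+$, and every cell lying between two low cells has density within $\delta$ of $\rho_-$. By Lemma~\ref{lem:dom} and the ergodic theorem for $\nu_\pm$, the region is orderly with conditional probability at least $1-\eps(L)$, whatever the configuration outside it. Here $\eps(L)\to0$ as $L\to\infty$.

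In an orderly region the high cells form one run and the low cells form another. All cells but four have density within $\delta$ of the corresponding $\rho_\pm$. Let $\varrho_z(s)$ be the density of $[z,z+s)$. If $\Lambda$ is large enough, it follows that
\[
\int_L^{\Lambda L}\pi(\varrho_z(s))\frac{\mathrm{d}s}s\le\delta\log\Lambda+C\le2\delta\log\Lambda .
\]

The regions with $L=1,\Lambda,\Lambda^2,\dots$ are disjoint, and $O(\log M)$ of them fit into $I$. Under the Gibbs measure in $I$ with empty boundary condition, condition on them one after the other. The probability that more than $\delta\log M/\log\Lambda$ of them fail to be orderly is smaller than any power of $1/M$. The weight $W_I$ is at most $M^C$ times this Gibbs measure, by Lemma~\ref{lem:upper} and because the mirror terms are $O(\log M)$. So after discarding an event of weight at most $1/M$, we have
\begin{equation}\label{eq:pure}
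\int_1^{S}\pi(\varrho_z(s))\frac{\mathrm{d}s}s\le C\delta\log M
\end{equation}
for every integer $z\in I$, where $S$ is the distance from $z$ to the right end of $I$. The same holds for the densities to the left of $z$.

\emph{Step 2: locating a wall.} Let $Q\subset I$ have length $M$ and density outside $D$. Average \eqref{eq:pure} over the integers $z$ with $[z,z+M^{1-\sqrt\delta})\subset Q$. We find a scale $s\in[M^{1-2\sqrt\delta},M^{1-\sqrt\delta}]$ at which the mean of $\pi(\varrho_z(s))$ is at most $C\sqrt\delta$. The mean of $\varrho_z(s)$ is the density of $Q$ up to $o(1)$.

If all $\varrho_z(s)$ were at least $\rho_*-\Delta/4$, then $|\varrho_z(s)-\rho_+|\le3\pi(\varrho_z(s))$ for all $z$. The density of $Q$ would then be within $3C\sqrt\delta+o(1)$ of $\rho_+$, which is false for small $\delta$. So some interval of length $s$ in $Q$ has density below $\rho_*-\Delta/4$. Likewise, another has density above $\rho_*+\Delta/4$. By symmetry, assume that the denser one starts first.

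Let $z$ maximize $N_X(z)-\rho_*z$ over the integers between the start of the first interval and the end of the second. The maximum exceeds the values at both ends by $s\Delta/4-O(1)$, so $z$ is at distance at least $s\Delta/8$ from both. At scales $u\le s\Delta/8$, the density to the left of $z$ is at least $\rho_*-O(1/u)$, and the density to the right is at most $\rho_*+O(1/u)$. Split $I$ at $z$ into $I_1$ and $I_2$. By \eqref{eq:pure},
\begin{equation}\label{eq:sides}
\int_1^{|I_1|}|\varrho^\rt_{X_1}-\rho_+|\frac{\mathrm{d}u}u+\int_1^{|I_2|}|\varrho^\lt_{X_2}-\rho_-|\frac{\mathrm{d}u}u\le C\sqrt\delta\log M ,
\end{equation}
since the scales above $s\Delta/8$ have logarithmic measure at most $2\sqrt\delta\log M+O(1)$.

\emph{Step 3: its weight.} By \eqref{eq:sides} and Lemma~\ref{lem:cut}(a), cutting at $z$ gains a factor $M^{-\theta/2+C\sqrt\delta}$. Apply Lemma~\ref{lem:upper} to the two pieces. The ends at $z$ have cost at most $C\sqrt\delta\log M$, by (iii) and \eqref{eq:sides}. The outer ends have cost $o(\log M)$, by (ii) up to scale $\min\{M,|I_j|\}$ and by (i) beyond it. There are $O(M)$ choices of $z$. Altogether
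\[
W_I(\mathcal M(I,M,D))\le M^{-1}+M^{1-\theta/2+C\sqrt\delta+o(1)} .
\]
As $\theta/2-1<1$ and $\delta$ is arbitrarily small, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}
Take $D_\pm$ as above, at $(\beta_0,\mu_0)$. The gap between them is at least $\Delta-w$. Since $\theta>2$, we can choose $w$ and then $\eps$ arbitrarily small such that condition (i) of Proposition~\ref{prop:crit} holds strictly and $2\eps b<\theta/2-1$. The number $B$ can be taken constant near $(\beta_0,\mu_0)$. Fix $M_0$ so large that (ii) holds strictly and that Proposition~\ref{prop:wall} applies with $\sigma=2\eps b$.

The measures $W_I$ depend continuously on $(\beta,\mu)$ in total variation, uniformly for $|I|\le8M_0$. Hence (i)--(iii) hold in a neighborhood of $(\beta_0,\mu_0)$. Fix a small $h>0$. By \eqref{eq:usc}, for $\beta$ close to $\beta_0$ the densities at $\mu_0-h$ and $\mu_0+h$ lie on opposite sides of the midpoint of the gap. Proposition~\ref{prop:crit} gives a transition in $[\mu_0-h,\mu_0+h]$ with densities within $w+\eps^2$ of the original ones. As $h,w,\eps$ are arbitrarily small, the theorem follows. \qed

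\section{Low temperature and the van der Waals chain}\label{sec:appl}

\subsection{Proofs of Theorem~\ref{thm:low} and Corollary~\ref{cor:end}}
Enlarge $R$ so that $\frac34c\le-r^2v(r)\le\frac54c$ for $r\ge R$. Let $e_0=\inf_{X\neq\emptyset}U(X)/|X|$, which is finite. To \emph{compress} a configuration means to reduce every spacing larger than $R$ to $R$. This increases the energy of no pair. If two atoms are $k$ spacings apart and at distance at least $2Rk$, it lowers their energy by at least
\[
v(2Rk)-v(Rk)\ge\frac{c}{4R^2k^2}.
\]

Put $\rho_0=1/(10R)$, $D_-=[0,\rho/2]$ and $D_+=[1/(8R),2]$. Let $M$ be large, $h=1/M$ and $\mu\le\beta(e_0+h)$. Then $p\le1+\beta$, so we may take $B\le Cb$ with $C$ depending only on $v$.

Let $M\le|I|\le8M$. Suppose $X\subset I$ has an interval of length $M$ with $n$ atoms, where $\rho M/2<n<M/(8R)$. Form a long row of alternately reflected copies of $X$, separated by gaps $R$. In any copy in the interior of the row, the $n+1$ spacings that meet this interval have total length at least $M$. Let $k\le n$ and $j=\lceil k/2\rceil$. These spacings are covered by at most $2n/j$ runs of $j$ consecutive spacings, so one run has length at least $Mj/(2n)\ge2Rk$. It is contained in at least $k/2$ runs of $k$ spacings. Summing over $k$, compression gains at least $\frac c{8R^2}\log n$ for every two copies.

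The compressed row has energy at least $e_0$ per atom. Apply Lemma~\ref{lem:cut}(b), in which the profiles now match at each junction, and let the number of copies tend to infinity. Using $p\ge0$ and $h|X|\le9$, we get
\[
H_I(X)\ge\frac{\kappa}{16R^2}\log\frac{\rho M}2-9\beta-O(B).
\]
Fix $\eps<\eps_0$ so small that $\eps\le1/(64R^2)$, $\eps^2<\min\{\rho/2,1/(40R)\}$, and $8\eps$ is smaller than the square of the gap. Then fix $M_0=M$ large, independently of $\beta\geq1$, so that (ii) in Proposition~\ref{prop:crit} holds and the last bound is at least $\frac{3\kappa}{64R^2}\log M$. Since $\int\mathrm{d}X\le\e^{8M}$, condition (iii) holds for large $\beta$. So does (i), because $\sqrt b=o(\kappa)$.

It remains to see that the density crosses the gap. It tends to $0$ as $\mu\to-\infty$. Take a compressed configuration of $n'$ atoms with energy below $(e_0+h/3)n'$. A neighborhood of it obeys the same energy bound. Repeating such configurations with period $(n'+1)R$ gives
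\[
\liminf_{\beta\to\infty}\beta^{-1}p(\beta,\beta(e_0+h))\ge\frac h{3R}.
\]
Also $p(\beta,\beta e_0)\le1$. By convexity, $\rho_-\ge1/(4R)$ at $\mu=\beta(e_0+h)$ for large $\beta$. Proposition~\ref{prop:crit} now proves Theorem~\ref{thm:low}.

For the corollary, let $\mathcal T$ be the set of $\beta$ at which a transition occurs. It is nonempty by Theorem~\ref{thm:low}. By Theorem~\ref{thm:thouless} it lies in $[2/c,\infty)$, and the jumps are bounded below as long as $\beta$ stays bounded. The corresponding values of $\mu$ then stay bounded too, so $\mathcal T$ is closed by \eqref{eq:usc}. At its minimum, Theorem~\ref{thm:stab} rules out $2<\theta<4$. \qed

\subsection{Proof of Theorem~\ref{thm:vdw}}\label{sec:vdw}
The second term in \eqref{eq:vdw} contributes $O(\gamma)$ to the energy per atom. By \cite{KUH63,LP66}, the pressure therefore converges to the Legendre transform of \eqref{eq:mf} as $\gamma\to0$. The convergence is locally uniform in $(\beta,\mu)$, by convexity.

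\emph{Step 1: for fixed $\beta>\beta^*$ and small $\gamma$ there is a transition.} We use Section~\ref{sec:weights} with $R=2$ and $A=\beta\alpha\e^{2\gamma}$. Then
\[
\phi(r)=\kappa\bigl[(r+2)^{-2}-(r+\gamma^{-1})^{-2}\bigr],
\]
and we may take $B=O(\log\frac1\gamma)$ for bounded $\mu$. Let $\rho^*_\pm$, $\mu^*$ and $p^*$ be the coexisting densities, chemical potential and pressure of the Maxwell construction. The function
\[
\psi(\rho)=\rho\log\frac\rho{1-\rho}-\rho-\beta\alpha\rho^2-\mu^*\rho+p^*
\]
satisfies $\psi(\rho)\ge c_1\pi(\rho)^2$ with $c_1>0$, where now $\pi(\rho)=\dist(\rho,\{\rho_-^*,\rho_+^*\})$. Put $D_\pm=[\rho_\pm^*-w/2,\rho_\pm^*+w/2]$. Since $\kappa\Delta_{\rm vdW}^2>2$, we can fix $w,\eps$ such that (i) in Proposition~\ref{prop:crit} holds. Then (ii) holds for $M_0=\gamma^{-q}$ with a large fixed $q$.

To check (iii), first consider an interval $Q$ of length $T/\gamma$ with fixed $T\geq2$. Let $E$ be the event that some subinterval of length $1/\gamma$ has a density $\rho$ with $\pi(\rho)\ge w/4$. Divide $Q$ into equal cells of length $\ell\sim\gamma^{-1/2}$. The number of choices for their occupation numbers is $\e^{o(1/\gamma)}$. The configurations of $n$ atoms in a cell have volume
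\[
\frac{(\ell+1-n)^n}{n!}\le\exp\Bigl(-(\ell+1)\Bigl(\rho\log\frac\rho{1-\rho}-\rho\Bigr)\Bigr),\qquad\rho=\frac n{\ell+1}.
\]
After rescaling $Q$ to $[0,T]$, these values form a step function $\rho(x)$. The inverse-square terms in $H_Q$ are $O(\log\frac1\gamma)$. The exponential terms, including the mirror terms, equal
\[
-\frac{\beta\alpha}{2\gamma}\iint k(x,y)\rho(x)\rho(y)\dd x\dd y+o(1/\gamma),\qquad k(x,y)=\e^{-|x-y|}+\e^{-x-y}+\e^{-(2T-x-y)} .
\]
Since $\int_0^Tk(x,y)\dd y\le2$, it follows that
\[
-\gamma\log W_Q(E)\ge\inf_\rho\Bigl\{\int\psi(\rho)+\frac{\beta\alpha}4\iint\e^{-|x-y|}(\rho(x)-\rho(y))^2\Bigr\}-2T|\mu-\mu^*|-o(1).
\]
The infimum runs over functions whose mean $\bar\rho$ on some unit interval has $\pi(\bar\rho)\ge w/4-o(1)$. On that interval, $\pi(\bar\rho)^2\le2\int\pi(\rho)^2+2\int(\rho-\bar\rho)^2$. So the infimum is at least a constant $c_2>0$ that does not depend on $T$.

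Now let $X\in\mathcal M(I,M_0,D)$ with $M_0\le|I|\le8M_0$. Consider the intervals of length $1/\gamma$ at distance at least $3T/\gamma$ from the ends of $I$. If all of them had densities with $\pi<w/4$, then by sliding they would all be near the same $\rho_\pm^*$. Every interval of length $M_0$ would then have density in $D$. Hence $E$ occurs in one of $O(M_0)$ fixed intervals $Q$, each at distance at least $T/\gamma$ from the ends. Cut $Q$ out with Lemma~\ref{lem:cut}(a), and bound the two remaining pieces by their total mass. This gives
\[
-\gamma\log W_I(\mathcal M(I,M_0,D))\ge c_2-O(\e^{-T})-2T|\mu-\mu^*|-o(1).
\]
Choose $T$ large and then $h$ small. For $|\mu-\mu^*|\le h$ and small $\gamma$ the right side is at least $c_2/2$, which implies (iii). By \eqref{eq:usc}, the densities at $\mu^*\pm h$ lie on opposite sides of the midpoint of the gap. Proposition~\ref{prop:crit} gives a transition.

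\emph{Step 2: the endpoint.} By Step 1, $\limsup\beta_{\rm c}\le\beta^*$. Take any sequence $\gamma\to0$ and a transition at $\beta_{\rm c}$ for each $\gamma$. The jumps are bounded below by Theorem~\ref{thm:thouless}, so the values of $\mu$ stay bounded. Along a subsequence, $(\beta_{\rm c},\mu)$ converges to a point $(\beta',\mu')$ with $\beta'\le\beta^*$. By Theorem~\ref{thm:thouless} and \eqref{eq:usc},
\[
2\le\liminf\theta\le\limsup\theta\le\beta'c\,\Delta_{\rm vdW}(\beta')^2\le2 .
\]
Hence $\beta_{\rm c}\to\beta^*$ and $\theta\to2$, and $[\rho_-,\rho_+]$ converges to the Maxwell interval at $\beta^*$. Distinct transitions at the same temperature have nonoverlapping density intervals, so for small $\gamma$ there is only one. It has $\theta<4$, and Corollary~\ref{cor:end} gives $\theta=2$. \qed

\end{document}
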